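\documentclass[12pt]{article}
\usepackage{a4wide,bm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bth}{\bm\theta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vv}[1]{\mathbf{#1}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\II}{\mathrm{I}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\noindent\emph{Proof. }}
\newcommand{\epf}{\hfill$\boxtimes$\medskip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Inhomogeneous Transference without Loss\\ and Diophantine Approximation on Manifolds}
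\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Beresnevich and Velani proved that an extremal contracting measure is inhomogeneously extremal. Their transference preserves the exponent of approximation, but not the approximating function.

We show that for simultaneous approximation on manifolds nothing need be lost. Let $\psi$ be any non-increasing function and $\bth$ any shift. On every manifold with H\"older continuous tangent planes, almost every $(\psi,\bth)$-approximable point is $\psi$-approximable. No curvature or Diophantine condition is imposed. In particular, such a manifold is of Khintchine type for convergence if and only if it is so inhomogeneously. We also prove a weighted version, and a multiplicative version with a summability hypothesis. Examples show that the main statement fails for $C^1$ curves, for friendly measures, and for multiplicative and dual approximation.
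\end{abstract}

\section{Introduction}

The metrical theory of Diophantine approximation on manifolds has two levels of precision. At the first, one asks for the exponent of approximation of a typical point. At the second, one asks for an analogue of Khintchine's theorem, which is sensitive to arbitrarily fine changes in the approximating function. Beresnevich \& Velani \cite{BV} discovered that at the first level the inhomogeneous theory follows from the homogeneous one. In their closing section they proposed adapting their techniques to convergence theorems of Khintchine type. The main result of this paper is a transference principle at this second level. We begin with the notation needed to state it.

\subsection{Approximable points}

An \emph{approximating function} is a non-increasing function $\psi:\N\to(0,1]$. Let $\|\cdot\|$ be the distance to the nearest integer. For an $n$-tuple $\Psi=(\psi_1,\dots,\psi_n)$ of positive functions and $\bth\in\R^n$, let $\cS(\Psi,\bth)$ be the set of $\vv y\in\R^n$ such that
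$$
\|qy_i+\theta_i\|<\psi_i(q)\qquad(1\le i\le n)
$$
for infinitely many $q\in\N$. We write $\cS(\psi,\bth)$ if every $\psi_i$ equals $\psi$. The set $\cS^\times(\psi,\bth)$ is defined in the same way by the inequality $\prod_i\|qy_i+\theta_i\|<\psi(q)$. We omit $\bth$ when it is zero. The definitions also make sense when $\bth$ is a function of $\vv y$.

Let $\cM$ be a submanifold of $\R^n$ of positive dimension, with Riemannian measure $\mu$. We say that $\cM$ is $C^{1+}$ if it is locally the graph of a map with H\"older continuous derivative. It is \emph{extremal} if $\mu(\cS(q^{-w}))=0$ for all $w>1/n$. It is of \emph{Khintchine type for convergence} if $\mu(\cS(\psi))=0$ for every approximating function with $\sum\psi(q)^n<\infty$. If the same holds for $\cS(\psi,\bth)$ and all $\bth\in\R^n$, it is of \emph{inhomogeneous Khintchine type for convergence}.

\subsection{Homogeneous theory}

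Kleinbock \& Margulis \cite{KM} proved that non-degenerate manifolds are extremal, and indeed strongly (that is, multiplicatively) extremal. This was extended to friendly measures in \cite{KLW}. That non-degenerate manifolds are of Khintchine type for convergence was shown by Vaughan \& Velani \cite{VV} for planar curves and by Beresnevich \& Yang \cite{BY} in general. Weighted and multiplicative versions are due to Beresnevich, Datta \& Yang \cite{BDY}. Chow, Srivastava, Technau \& Yu \cite{CSTY} independently obtained the multiplicative version for smooth manifolds. For affine subspaces the answer depends on their Diophantine properties; see Huang \cite{Hu} and \cite{CSTY}.

\subsection{Inhomogeneous theory}

The following is Theorem 1 of \cite{BV}, together with its consequence Theorem 4A.

\medskip
\noindent\textbf{Theorem BV } {\it A (strongly) extremal measure on $\R^{m\times n}$ which is (strongly) contracting almost everywhere is inhomogeneously (strongly) extremal. In particular, every extremal differentiable submanifold of $\R^n$ is inhomogeneously extremal for simultaneous approximation.}
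\medskip

Ghosh \& Marnat \cite{GM} extended this to non-critical exponents, and weighted exponents are treated in \cite{CGGMS}. The method shrinks the approximating function at each dyadic scale by a factor, and these factors must be summable. It therefore costs more than a logarithm, which is too much for a statement of Khintchine type.

Inhomogeneous theorems of Khintchine type have instead been proved for particular classes of manifolds. Planar curves are treated in \cite{BVV}, manifolds of large dimension with a curvature condition in \cite{BVVZ}, and all non-degenerate manifolds by Beresnevich \& Datta \cite{BD}. For the dual theory see \cite{BBV}. All these proofs use the curvature or non-degeneracy of the manifold.

\subsection{Statement of results}

For weighted and multiplicative problems we use the condition of \cite[Theorem 4B]{BV}:
\begin{equation}\label{tan}
\text{at almost every point, no coordinate axis is orthogonal to the tangent plane of $\cM$.}
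\end{equation}
Let $\Psi$ be an $n$-tuple of approximating functions and $\psi_*=\min_i\psi_i$. Call $\Psi$ \emph{admissible} if there is $A_0\ge1$ such that, whenever $q\le q'$ and $\psi_*(q)\le2\psi_*(q')$,
\begin{equation}\label{adm}
q'\le A_0q\qquad\text{or}\qquad\psi_i(q)\le A_0\psi_i(q')\ \text{ for all }i.
\end{equation}
This holds if the $\psi_i$ are positive powers of one approximating function. It also holds if $q^c\psi_*(q)$ is non-increasing for some $c>0$.

\begin{theorem}\label{t1}
Let $\cM$ be a $C^{1+}$ submanifold of $\R^n$, let $\bth:\cM\to\R^n$ be locally Lipschitz (for example, constant), and let $A\ge1$.
\begin{itemize}
\item[{\rm(A)}] For every approximating function $\psi$,
$$\mu\big(\cS(A\psi,\bth)\smallsetminus\cS(\psi)\big)=0.$$
\item[{\rm(B)}] If \eqref{tan} holds, then $\mu\big(\cS(A\Psi,\bth)\smallsetminus\cS(\Psi)\big)=0$ for every admissible $\Psi$.
\end{itemize}
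\end{theorem}

Here $\cM$ need not be extremal, and $\psi$ is subject to no convergence condition. Power functions show that at almost every point the inhomogeneous simultaneous exponent is at most the homogeneous one. For $C^{1+}$ manifolds this recovers the upper bounds for that exponent in \cite{BV,GM}. General functions immediately give the following.

\begin{theorem}\label{t2}
A $C^{1+}$ submanifold of $\R^n$ is of Khintchine type for convergence if and only if it is of inhomogeneous Khintchine type for convergence.
\end{theorem}

Thus the convergence half of the Khintchine theorem in \cite{BD} follows from the statement of \cite{BY} alone. Any homogeneous convergence theorem for affine subspaces or their $C^{1+}$ submanifolds transfers in the same way. Also, non-degenerate manifolds satisfy \eqref{tan}, and for them \cite[Theorem 1.1]{BDY} gives $\mu(\cS(\Psi))=0$ when $\sum\psi_1(q)\cdots\psi_n(q)<\infty$. Theorem \ref{t1}B extends this to every shift when $\Psi$ is admissible.

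In the multiplicative case, what transfers without loss is the hypothesis of the Borel--Cantelli lemma. Given $\psi$ and $l\in\N$, let $\mathcal E_l$ be the set of $\bm\ve\in\{1,\frac12,\frac14,\dots\}^n$ with $\psi(2^l)/2<\ve_1\cdots\ve_n\le\psi(2^l)$. Let $\HH(l,\bm\ve)$ be the set of $\vv y$ such that $\|qy_i\|<\ve_i$ $(1\le i\le n)$ for some $1\le q\le2^l$.

\begin{theorem}\label{t3}
Let $\cM$ and $\bth$ be as in Theorem \ref{t1}B and let $\psi$ be an approximating function. Then
$$
\sum_{l\in\N}\sum_{\bm\ve\in\mathcal E_l}\mu(\HH(l,\bm\ve))<\infty\qquad\Longrightarrow\qquad\mu(\cS^\times(\psi,\bth))=0.
$$
\end{theorem}

One would like Theorem \ref{t1} to hold in the whole setting of Theorem BV. It does not.

\begin{theorem}\label{t4}
The conclusion of Theorem \ref{t1}A can fail, with $A=1$ and constant $\bth$, in each of the following situations:
\begin{itemize}
\item[{\rm(A)}] $\mu$ is replaced by a friendly (hence contracting) measure on $\R$;
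\item[{\rm(B)}] $\cM$ is a line segment in $\R^2$ and the approximation is dual;
\item[{\rm(C)}] $\cM$ is a $C^1$ curve in $\R^2$;
\item[{\rm(D)}] $\cM$ is a line segment in $\R^6$ satisfying \eqref{tan} and $\cS$ is replaced by $\cS^\times$.
\end{itemize}
\end{theorem}

Theorems \ref{t1} and \ref{t3} follow from an inequality for curves, Theorem \ref{t5}. As in \cite{BV}, we use that the difference of two inhomogeneous solutions is a homogeneous one. We count integer points in boxes stretched along the tangent, a device from \cite{B12,BY,BD,BDY}. Those papers control the count by quantitative non-divergence. We bound it instead by the total length of the gaps in the set of points having no homogeneous solution.

\section{A quantitative transference principle}

Fix $\kappa\ge1$, $0<\gamma\le1$ and $A\ge1$. Let $\vv f,\bth:\R\to\R^n$ satisfy $f_1(x)=x$ and
\begin{equation}\label{curve}
|f_i'(x)|\le\kappa,\qquad|f_i'(x)-f_i'(x')|\le\kappa|x-x'|^\gamma,\qquad|\theta_i(x)-\theta_i(x')|\le\kappa|x-x'|.
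\end{equation}
A \emph{chain} consists of a set $\vv T\subset\N$ and numbers $Q_t\ge1$ and $\ve_{t,1},\dots,\ve_{t,n}\in(0,1]$, for $t\in\vv T$. We require that $Q_t$ is non-decreasing in $t$, that each $\ve_{t,i}$ is non-increasing in $t$, and that
$$
\ve_t:=\ve_{t,1}=\min_i\ve_{t,i}\in[2^{-t},2^{1-t}).
$$
The associated homogeneous and inhomogeneous sets are
\begin{align*}
\HH_t&=\{x\in\R:\ \|qf_i(x)\|<\ve_{t,i}\ (1\le i\le n)\text{ for some }1\le q\le Q_t\},\\
\II_t&=\{x\in\R:\ \|qf_i(x)+\theta_i(x)\|<A\ve_{t,i}\ (1\le i\le n)\text{ for some }2\kappa\le q\le AQ_t\}.
\end{align*}
We write $|X|$ for the Lebesgue measure of $X\subset\R$.

\begin{theorem}\label{t5}
There is $C=C(n,\kappa,\gamma,A)$ such that, for every chain, every compact interval $J$ with $|J|\le1$ and every $t_0\in\N$,
$$
\Big|J\cap\bigcup_{t\ge t_0}\II_t\Big|\ \le\ C\,\Big|J\cap\bigcup_{t\ge t_0}\HH_t\Big|+C\,2^{-\gamma t_0/20}.
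$$
\end{theorem}

We give the applications before the proof. Both use slicing, as in \cite[\S2.3]{BV}. Suppose that the $j$-th axis is not orthogonal to the tangent plane at a point of $\cM$. Near that point, $\cM$ is a graph over a box in a coordinate subspace containing that axis. Fixing the other coordinates of the box gives curves parameterised by $x=y_j\in J$. Relabel $j$ as $1$, and extend $\vv f$ affinely and $\bth$ by constants outside $J$. Then \eqref{curve} holds uniformly. By Fubini's theorem, measure estimates on these curves pass to a neighbourhood of the point in $\cM$.

\subsection{Proof of Theorem \ref{t1}}

We claim that for any chain
\begin{equation}\label{ae}
\big|\limsup\II_t\smallsetminus\limsup\HH_t\big|=0.
\end{equation}
Fix $t_1$ and let $Y=\limsup\II_t\smallsetminus\bigcup_{t\ge t_1}\HH_t$. Letting $t_0\to\infty$ in Theorem \ref{t5} gives $|J\cap Y|\le C|J\smallsetminus Y|$ for every $J$. So $Y$ has no density point, and \eqref{ae} follows.

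Let $\Psi$ be admissible, as $(\psi,\dots,\psi)$ always is. We may assume that $\psi_*(q)\to0$, since otherwise $\cS(\Psi)=\R^n$ by Dirichlet's theorem. Let $\vv T$ be the set of $t\in\N$ for which $P_t=\{q:2^{-t}\le\psi_*(q)<2^{1-t}\}$ is non-empty. Let $q$ and $q'$ be the least and greatest elements of $P_t$. Put $Q_t=q$ if the first alternative of \eqref{adm} holds, and $Q_t=q'$ otherwise. Put $\ve_{t,i}=\psi_i(Q_t)$. Every $r\in P_t$ then satisfies $r\le A_0Q_t$ and $\psi_i(r)\le A_0\ve_{t,i}$. Hence a point of $\cS(A\Psi,\bth)$ satisfies the inequalities defining $\II_t$, with $AA_0$ in place of $A$, for infinitely many $t$.

Split $\vv T$ into $n$ classes according to an index $j$ at which $\ve_{t,j}$ is least, and for each class slice $\cM$ in the $j$-th coordinate. In (B) this is possible near almost every point by \eqref{tan}. In (A) we may use any $j$, and near each point some $j$ is available. Each class is a chain. By \eqref{ae}, almost every $x\in\limsup\II_t$ lies in infinitely many $\HH_t$. The corresponding $q\le Q_t$ satisfy $\|qf_i(x)\|<\psi_i(Q_t)\le\psi_i(q)$. If $x$ is irrational, infinitely many different $q$ occur, because $\|qx\|<\ve_t\to0$. Thus $\vv f(x)\in\cS(\Psi)$. \epf

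\subsection{Proof of Theorem \ref{t3}}

If $\psi(2^l)\ge2^{1-l}$, then $\HH(l,\bm\ve)=\R^n$ for $\bm\ve\in\mathcal E_l$ by Minkowski's theorem. So $\psi(2^l)<2^{1-l}$ for large $l$.

Suppose that $2^l\le q<2^{l+1}$ and $\prod_i\|qy_i+\theta_i\|<\psi(q)$. Increase the factors to numbers in $(0,1]$ with product $\psi(2^l)$, and round these down to powers of $2$. Then double entries smaller than $1$, one at a time, until the product exceeds $\psi(2^l)/2$. This gives $\bm\ve\in\mathcal E_l$ with $\|qy_i+\theta_i\|<2\ve_i$ for all $i$.

Apply Theorem \ref{t5} with $A=2$ to the one-element chain $(2^l,\bm\ve)$, slicing in a coordinate for which $\ve_j$ is least. For large $l$, the points having such a solution meet a fixed small neighbourhood in measure
$$\ll\mu(\HH(l,\bm\ve))+\psi(2^l)^{\gamma/(20n)}.$$
Since $\#\mathcal E_l\ll|\log\psi(2^l)|^{n-1}$, these bounds have a finite sum. The Borel--Cantelli lemma completes the proof. \epf

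\section{Preliminaries for Theorem \ref{t5}}

In this section and the next, implied constants depend only on $n,\kappa,\gamma,A$. We may assume that $t_0$ is large and that $t\ge t_0$ for all $t\in\vv T$. We may also assume that the compact set
$$E=J\smallsetminus\bigcup_t\HH_t$$
is non-empty. Minkowski's theorem then gives $Q_t<\ve_t^{-n}\le2^{nt}$.

Given $t$, let $T$ be the power of $2$ with $T\le t<2T$, and put
$$
F=2^{\gamma T/10},\qquad K=F^3,\qquad\rho=2^{-t_0/4}.
$$
Note that $F^4\ve_t\le2^{-T/2}<\rho$.

\subsection{Integer points in tangent boxes}

For $\vv v=(q,p_1,\dots,p_n)$ write $q(\vv v)=q$, and $x_{\vv v}=p_1/q$ if $q\ne0$. Define the linear forms
$$
\xi_x(\vv v)=qx-p_1,\qquad\zeta_{x,i}(\vv v)=qf_i(x)-p_i-f_i'(x)\xi_x(\vv v)\quad(2\le i\le n).
$$
For $B,R>0$ let
\begin{align*}
\cB_t(x;B,R)&=\{\vv v\in\R^{n+1}:\ |q|\le B,\ \ |\xi_x(\vv v)|\le R\ve_t,\ \ |\zeta_{x,i}(\vv v)|\le\ve_{t,i}/8\ \ (2\le i\le n)\},\\
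D_t(x;B,R)&=R^{-1}\,\#\big(\Z^{n+1}\cap\cB_t(x;B,R)\big).
\end{align*}
If $R\le F^4$, the only integer point of this box with $q=0$ is $\vv0$.

\begin{lemma}\label{count}
Multiply the $n+1$ sides of one of these boxes by factors $c_j\ge1$ and translate the result. The number of integer points is multiplied by at most $\prod_j3c_j$.
\end{lemma}

\pf Cut the $j$-th side into $\lceil2c_j\rceil$ equal parts. The difference of two points in the same cell lies in the original box. \epf

\begin{lemma}\label{flat}
If $\vv v\in\Z^{n+1}$ and $|\xi_x(\vv v)|,|\xi_{x'}(\vv v)|\le F^4\ve_t$, then $|\zeta_{x',i}(\vv v)-\zeta_{x,i}(\vv v)|\le\ve_t/8$.
\end{lemma}

\pf The difference equals
$$q\big(f_i(x')-f_i(x)-f_i'(x)(x'-x)\big)-\big(f_i'(x')-f_i'(x)\big)\xi_{x'}(\vv v).$$
If $q=0$, then $p_1=0$ and this vanishes. Otherwise $|x'-x|\le|q||x'-x|\le2F^4\ve_t$. By \eqref{curve} the difference is then at most $6\kappa F^8\ve_t^{1+\gamma}\le12\kappa2^{-\gamma T/5}\ve_t$ in absolute value. \epf

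\begin{lemma}\label{sep}
Let $x\in E$, $\tau\in\vv T$ and $\vv0\ne\vv v\in\Z^{n+1}$. If $|q|\le Q_\tau$ and $|\zeta_{x,i}(\vv v)|\le\ve_{\tau,i}/2$ for all $i$, then $|\xi_x(\vv v)|\ge\ve_\tau/(2\kappa)$.
\end{lemma}

\pf Otherwise $|qf_i(x)-p_i|<\ve_{\tau,i}\le1$ for $1\le i\le n$. This gives $x\in\HH_\tau$ if $q\ne0$, and $\vv v=\vv0$ if $q=0$. \epf

\subsection{Gaps}

Let $J^+$ be the open $\rho$-neighbourhood of $J$. A \emph{gap} is a component $G$ of $J^+\smallsetminus E$. The gaps have total length
$$\Delta=|J\smallsetminus E|+2\rho.$$
Call $\vv v\in\Z^{n+1}$ a \emph{$t$-point} if $0<|q|\le Q_t$, $x_{\vv v}\in J^+$ and $|qf_i(x_{\vv v})-p_i|\le\ve_{t,i}/2$ for all $i$. In that case $\HH_t$ contains the open interval with centre $x_{\vv v}$ and radius $\ve_t/(2\kappa|q|)$. Hence $x_{\vv v}$ lies in a gap $G$, and we say that $\vv v$ \emph{belongs to} $G$. Moreover,
\begin{equation}\label{gap}
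\kappa|G|\ge\ve_t/|q|\ge2^{-2(n+1)T}.
\end{equation}
For the two outer gaps this holds because they have length at least $\rho$.

Let $r_t(G)$ be the maximum of $\ve_t/|q|$ over the $t$-points belonging to $G$, or $0$ if there are none. Let $g_T(G)=\min\{|G|,2^{-T/2}\}$ if $\kappa|G|\ge2^{-2(n+1)T}$, and $g_T(G)=0$ otherwise.

\begin{lemma}\label{sum}
For every gap, $\sum_tr_t(G)\ll|G|$ and $\sum_Tg_T(G)\ll|G|$.
\end{lemma}

\pf Let $s$ be least with $r_s(G)>0$, if there is such an index, and write $r_s(G)=\ve_s/q_s$. For $t\ge s$, a $t$-point with $|q|<q_s$ is also an $s$-point, so it cannot belong to $G$. Therefore
$$\sum_tr_t(G)\le\sum_{t\ge s}\ve_t/q_s\le3r_s(G)\le3\kappa|G|.$$
In the second sum, the terms with $2^{-T/2}<|G|$ decrease geometrically. Among the other powers of two $T$, only $O(1)$ satisfy $\kappa|G|\ge2^{-2(n+1)T}$. \epf

\subsection{Averaging}

Define compact sets $E_0=E$ and
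$$
E_{k+1}=\{x\in E_k:\ |E_k\cap[x-r,x+r]|\ge r\text{ for all }0<r\le\rho\}.
$$
By the Hardy--Littlewood maximal inequality,
\begin{equation}\label{max}
|J^+\smallsetminus E_{k+1}|\ll|J^+\smallsetminus E_k|.
\end{equation}

\begin{lemma}\label{av}
For all $k\ge0$ and $B>0$,
\begin{align}
\int_{E_{k+1}}D_t(x;B,F)\,dx&\ll F^{-1}+\int_{E_k}D_t(x;B,K)\,dx,\label{av1}\\
|E_{k+1}\cap\II_t|&\ll F^{-1}+\int_{E_k}D_t(x;Q_t/2,K)\,dx.\label{av2}
\end{align}
\end{lemma}

\pf The zero vector contributes at most $F^{-1}$ to the left of \eqref{av1}. Any other $\vv v$ that occurs has $q\ne0$ and contributes at most $2\ve_t/|q|$. For each such $\vv v$ choose $x\in E_{k+1}$ with $\vv v\in\cB_t(x;B,F)$. The points $x'\in E_k$ with
\begin{equation}\label{near}
|x'-x|\le K\ve_t/|q|
\end{equation}
form a set of measure at least $K\ve_t/|q|$. For all of them $\vv v\in2\cB_t(x';B,K)$, by Lemma \ref{flat}. Thus
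\begin{equation}\label{fub}
\sum_{\vv v}\frac{\ve_t}{|q|}\le\frac1K\int_{E_k}\#\big(\Z^{n+1}\cap2\cB_t(x';B,K)\big)\,dx',
\end{equation}
and Lemma \ref{count} gives \eqref{av1}.

For \eqref{av2}, note that $qx+\theta_1(x)$ increases at a rate between $q/2$ and $3q/2$ when $q\ge2\kappa$. So the denominators $q\le K$ contribute $\ll K\ve_t\le F^{-1}$. Each $\vv v$ with $q>K$ contributes $\ll\ve_t/q$. If it occurs, choose $x\in E_{k+1}$ with $|qf_i(x)-p_i+\theta_i(x)|<A\ve_{t,i}$ for all $i$. Let $x'$ satisfy \eqref{near}, so that $|x'-x|\le\ve_t$, and put $\vv v'=\vv v-(0,\bth(x'))$. Then $|\xi_{x'}(\vv v')|\ll K\ve_t$, and \eqref{curve} gives
$$
|\zeta_{x',i}(\vv v')|\ll q|x'-x|^{1+\gamma}+|x'-x|+\ve_{t,i}\ll\ve_{t,i}.
$$
Hence $\vv v$ lies in a bounded dilate of $\cB_t(x';Q_t/2,K)$, translated by a vector depending only on $x'$. We conclude as in \eqref{fub}, using Lemma \ref{count}. \epf

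\section{Proof of Theorem \ref{t5}}

We estimate the integral in \eqref{av2} by raising the bound on $|q|$ from $1/2$ to $Q_t/2$ in a bounded number of steps. At each step, either no new denominators appear near $x$, or they can be accounted for by gaps.

\subsection{The contribution of new denominators}

\begin{proposition}\label{key}
Let $1/2\le B<B'\le\min\{FB,Q_t/2\}$. Let $\tau$ be the least element of $\vv T$ with $Q_\tau\ge2B$, so that $\tau\le t$. Let $X$ be the set of $x\in E$ for which $\cB_t(x;B',F)$ contains an integer point with $|q|>2B$. Then
$$
\int_XD_t(x;B',K)\,dx\ll\sum_Gw(G),\qquad\text{where}\quad w(G)=r_t(G)+2^{\tau-t}g_T(G).
$$
\end{proposition}

\pf \textbf{Step 1.} Fix $x\in X$. Among the integer points in the definition of $X$, choose $\vv v$ with $|\xi_x(\vv v)|=R\ve_t$ least, and put $a=|q(\vv v)|$. By Lemma \ref{sep}, $0<R\le F$. Let $Z=\Z^{n+1}\cap\cB_t(x;B,R)$. By minimality, every integer point of $\cB_t(x;B',R/2)$ lies in $\cB_t(x;2B,R)$. Two applications of Lemma \ref{count} give
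\begin{equation}\label{dz}
D_t(x;B',K)\ll\#Z/R.
\end{equation}
Let $U_x$ be the closed interval with centre $x$ and radius $4R\ve_t/a$. For $\vv z\in Z$ we have
$$
a/2\le|q(\vv v+\vv z)|\le3a/2\le Q_t,\qquad|\xi_x(\vv v+\vv z)|\le2R\ve_t,\qquad|\zeta_{x,i}(\vv v+\vv z)|\le\ve_{t,i}/4.
$$
Hence $x_{\vv v+\vv z}\in U_x\subset J^+$. Lemma \ref{flat} with $x'=x_{\vv v+\vv z}$ shows that $\vv v+\vv z$ is a $t$-point.

\medskip\noindent\textbf{Step 2.} Suppose that exactly $N\ge1$ of the points $\vv v+\vv z$ belong to a gap $G$. The endpoint $x^*$ of $G$ nearest to $x$ lies in $E\cap U_x$. Each of these $N$ points satisfies
$$|\xi_{x^*}(\vv v+\vv z)|\le\tfrac32a|G\cap U_x|\le12F\ve_t.$$
Apply Lemma \ref{flat} to two of them, $\vv v+\vv z$ and $\vv v+\vv z'$. We obtain
$$|\zeta_{x^*,i}(\vv z-\vv z')|\le|\zeta_{x,i}(\vv z-\vv z')|+\ve_t/4\le\ve_{\tau,i}/2.$$
Also $|q(\vv z-\vv z')|\le2B\le Q_\tau$. By Lemma \ref{sep}, the $N$ values of $\xi_{x^*}$ are $\ve_\tau/(2\kappa)$-separated. Therefore $N\ll1+a|G\cap U_x|/\ve_\tau$.

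Now $\ve_t/a\le\frac32r_t(G)$. Moreover $|G\cap U_x|\le g_T(G)$, by \eqref{gap} and because $|U_x|\le2^{-T/2}$. It follows that $N\ve_t/a\ll w(G)$. Summing over $G$ and using \eqref{dz}, we find that
\begin{equation}\label{local}
D_t(x;B',K)\,|U_x|\ll\#Z\,\frac{\ve_t}{a}\ll\sum_{G:\ \partial G\cap U_x\ne\emptyset}w(G).
\end{equation}

\medskip\noindent\textbf{Step 3.} Divide $\R$ into intervals $I$ of length $\ell=K\ve_t/B'$. If $x,x'\in I$, then by Lemma \ref{flat} the integer points of $\cB_t(x';B',K)$ lie in $2\cB_t(x;B',K)$. So $D_t(x';B',K)\ll D_t(x;B',K)$.

For each $I$, the $5r$-covering lemma gives disjoint intervals $U_x$, with $x\in X\cap I$, whose fivefold dilates cover $X\cap I$. The integral over $X\cap I$ is thus bounded by a constant times the sum of \eqref{local} over these $x$. Each $U_x$ has radius at most $2F\ve_t/B\le\ell$. Hence an endpoint of a gap lies in a selected interval for at most four $I$, and in at most one selected interval for each. Summing over $I$ proves the proposition. \epf

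\subsection{Completing the proof}

Let $m=\lceil20n/\gamma\rceil$ and $B_k=\frac12\min\{F^k,Q_t\}$ for $0\le k\le m$. Then $B_0=1/2$ and $B_m=Q_t/2$. Put
$$a_k=\int_{E_k}D_t(x;B_k,K)\,dx.$$
We have $a_0\le K^{-1}$, since only the zero vector is counted. If $B_{k+1}=B_k$, then $a_{k+1}\le a_k$.

If $B_{k+1}>B_k$, apply Proposition \ref{key} with $B=B_k$ and $B'=B_{k+1}$. Here $B=F^k/2$, so $\tau=\tau(T,k)$ depends on $t$ only through $T$. For $x\in E\smallsetminus X$, Lemma \ref{count} gives
$$
D_t(x;B',K)\ll D_t(x;B',F)\le D_t(x;2B,F)\ll D_t(x;B,F).
$$
Together with \eqref{av1} and the proposition, this yields
$$a_{k+1}\ll a_k+F^{-1}+\sum_Gw(G).$$
As $m$ is bounded, iteration and \eqref{av2} give
$$
|E_{m+1}\cap\II_t|\ll F^{-1}+\sum_G\Big(r_t(G)+\sum_k2^{\tau(T,k)-t}g_T(G)\Big).
$$
The inner sum is over the $k<m$ with $B_{k+1}>B_k$, and for these $\tau(T,k)\le t$.

Sum over $t$. The terms $F^{-1}\le2^{-\gamma t/20}$ contribute $\ll2^{-\gamma t_0/20}$. For fixed $T$ and $k$, the factors $2^{\tau(T,k)-t}$ have sum at most $2$. So by Lemma \ref{sum} the other terms contribute $\ll\Delta$. Finally, $|J\smallsetminus E_{m+1}|\ll\Delta$ by \eqref{max}. Thus
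$$\Big|J\cap\bigcup_t\II_t\Big|\ll\Delta+2^{-\gamma t_0/20}\ll|J\smallsetminus E|+2^{-\gamma t_0/20},$$
as required. \epf

\section{The limits of transference: proof of Theorem \ref{t4}}

The parameters of the last two sections are no longer in force. Implied constants are now absolute unless indicated.

\subsection{Friendly measures and dual approximation}

Let $\mu$ be the natural Hausdorff measure on the numbers in $(0,1)$ whose partial quotients are $1$ or $2$. It is Ahlfors regular of positive dimension, hence friendly. Let $\psi(q)=1/(q\log(q+2))$. The support of $\mu$ consists of badly approximable numbers, so it misses $\cS(\psi)$. Kurzweil's theorem \cite{Ku} states that if $x$ is badly approximable and $\psi$ is non-increasing with divergent sum, then $x\in\cS(\psi,\theta)$ for almost all $\theta$. By Fubini's theorem, $\cS(\psi,\theta)$ has full $\mu$-measure for some $\theta$. This proves (A).

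For (B) take $\cM=(0,1)\times\{\sqrt2\}$ and the inequality
$$\|q_1x+q_2\sqrt2+\theta\|<\max\{|q_1|,|q_2|\}^{-3}.$$
When $\theta=0$ it has finitely many solutions for almost all $x$: use the Borel--Cantelli lemma if $q_1\ne0$ and Liouville's inequality if $q_1=0$. By Baire's theorem, there is a $\theta$ for which it has infinitely many solutions with $q_1=0$, whatever the value of $x$. \epf

\subsection{Curves of class $C^1$}

We construct a Lipschitz function $g$ on $[0,1]$, together with $\psi$ and $\theta$, such that $(x,g(x))\in\cS(\psi,(0,\theta))\smallsetminus\cS(\psi)$ for almost all $x$. This proves (C), since $g$ agrees with a $C^1$ function on a set of positive measure \cite[3.1.16]{Fe}.

\medskip\noindent\emph{One stage of the construction.} Fix a small $\rho>0$ and a rational $\theta_0$. Let $g_0$ be a polygonal function with slopes in $[-\frac12,\frac12]$ and vertices of the form $(p_1/q,(p_2-\theta_0)/q)$. Let $\ve$ be sufficiently small in terms of these data.

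On a piece $I$ write $g_0(x)=sx+c$, and put $\lambda(\vv v)=sp_1+cq-p_2$. This is a rational form, and $qg_0(x)-p_2=\lambda(\vv v)+s(qx-p_1)$. The lattice $\Gamma=\{\vv v\in\Z^3:\lambda(\vv v)=0\}$ projects to a sublattice of some index $d$ in the $(q,p_1)$-plane. The integer solutions of $\lambda=-\theta_0$ form a non-empty coset $\Gamma'$ of $\Gamma$. Put
$$N=\rho d/\ve,\qquad\ell=d/N^2,\qquad\beta=12\rho.$$
Let $\cV$ be the set of primitive $\vv v\in\Gamma$ with $N/2\le q\le N$ and with $x_{\vv v}\in I$ at distance more than $\ell$ from $\partial I$. Independent $\vv v,\vv w\in\Gamma$ with positive denominators satisfy
\begin{equation}\label{farey}
|x_{\vv v}-x_{\vv w}|\ge d/(q(\vv v)q(\vv w)).
\end{equation}
So the points $x_{\vv v}$, $\vv v\in\cV$, are $\ell$-separated. By the usual count of primitive lattice points, a fixed interval $I'\subset I$ contains $\asymp|I'|/\ell$ of them when $\ve$ is small.

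For $\vv v\in\cV$, the values of $p_1-qx_{\vv v}$ on $\Gamma'$ form a progression with difference $d/q(\vv v)\le2\ve/\rho$. Choose a value $b_{\vv v}\in[2\ve/\rho,4\ve/\rho]$, and put $\beta_{\vv v}=48\ve/b_{\vv v}\in[\beta,2\beta]$. On $I$ define
$$
h(x)=\min\Big\{\beta\ell/4,\ \ \beta\dist(x,\partial I),\ \ \min_{\vv v\in\cV}\beta_{\vv v}|x-x_{\vv v}|\Big\}.
$$
Let $g=g_0+h$, $\theta=\theta_0-48\ve$ and $Q=\max_IN/\rho$.

\medskip\noindent\emph{Homogeneous solutions.} Suppose that $1\le q\le Q$, $|qx-p_1|\le\ve$ and $|qg(x)-p_2|\le\ve$. We may discard the $x$ within $\ell$ of $\partial I$. Since $Q\max h\to0$ as $\ve\to0$ and $\lambda$ is rational, the solution lies in $\Gamma$. We may take it primitive, and $qh(x)\le2\ve$.

If $q>N$, then \eqref{farey} gives $q|x-x_{\vv v}|\ge\ve/\rho-\ve$ for all $\vv v\in\cV$. Also $q\ell\ge\ve/\rho$. Thus $qh(x)\ge3\ve$, a contradiction. So $q\le N$, and the $x\in I$ with a solution have measure $\ll\ve N|I|/d=\rho|I|$.

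\medskip\noindent\emph{Inhomogeneous solutions.} Fix $\vv v\in\cV$. The points of $\Gamma'$ with $p_1-qx_{\vv v}=b_{\vv v}$ have denominators in a progression with difference $q(\vv v)$. For $x=x_{\vv v}+u$ with $0\le u\le\ell/8$, they satisfy
$$qx-p_1=qu-b_{\vv v},\qquad qg(x)-p_2+\theta=(s+\beta_{\vv v})(qu-b_{\vv v}).$$
Both quantities are less than $\ve$ in absolute value on the interval $|qu-b_{\vv v}|<\ve/2$. For $40N\le q\le N/\rho$ these intervals lie in $[0,\ell/8]$. They are disjoint, since $b_{\vv v}(1/q-1/q')\ge\ve/q$ for $q<q'$ in this range. Their total length is $\gg(\ve/N)\log(1/\rho)=\rho\ell\log(1/\rho)$. Hence, for small $\ve$, solutions occupy a proportion $\gg\rho\log(1/\rho)$ of each of finitely many prescribed intervals.

\medskip\noindent\emph{Iteration.} Start from the zero function and use $\rho_k=1/(k\log^2k)$ for $k\ge k_0$, with $k_0$ large. At stage $k$ choose a finite union $Y_k$ of closed intervals of inhomogeneous solutions. We can arrange that it occupies a proportion $\gg\rho_k\log(1/\rho_k)$ of each interval in the partition generated by the earlier $Y_j$.

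These solutions, and the homogeneous bound $O(\rho_k)$, persist under sufficiently small uniform changes of $g$ and $\theta$. Keep all later changes within this tolerance. To begin the next stage, make $\theta$ rational and move the vertices to the required form, changing the slopes by at most $2^{-k}$. All slopes remain in $[-\frac12,\frac12]$, because $\sum\rho_k$ is small.

Put $\psi(q)=\ve_k$ for $Q_{k-1}<q\le Q_k$, where $\ve_k$ decreases so fast that every $N$ at stage $k$ exceeds $Q_{k-1}$. Since $\sum\rho_k<\infty$, almost no point of the limit graph lies in $\cS(\psi)$. Since $\sum\rho_k\log(1/\rho_k)=\infty$, almost every $x$ lies in infinitely many $Y_k$. \epf

\subsection{Multiplicative approximation}

Here the units of a real quadratic field force many homogeneous solutions to occur at the same points, while the inhomogeneous solutions remain spread out.

Consider pairs $(L,\bth)$, where $\bth\in\R^6$ and $L$ is a segment given by $f_i(x)=s_ix+c_i$ for $0\le x\le1$, with $f_1(x)=x$ and $\frac12<s_i<2$.

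\begin{lemma}\label{mult}
Let $T$ be a large integer, $\Lambda=2^T$, and let $\cU$ be a non-empty open set of pairs. There is $V>0$ such that for all large $Q$ some pair in $\cU$ has the following properties, where
$$\psi(q)=\big(VT^{-2}/\max\{q,Q/\Lambda\}\big)^2.$$
\begin{itemize}
\item[{\rm(i)}] The $x$ with $\prod_i\|qf_i(x)\|\le\psi(q)$ for some $1\le q\le Q$ have measure $\ll1/T$.
\item[{\rm(ii)}] The $x$ with $\prod_i\|qf_i(x)+\theta_i\|<\psi(q)$ for some $Q/\Lambda\le q\le Q$ have measure $\gg1$.
\end{itemize}
\end{lemma}

To deduce (D), note that the measures in (i) and (ii) are respectively upper and lower semicontinuous in the pair. Apply the lemma with $T=k^2$, for all large $k$, inside nested neighbourhoods on which the earlier estimates persist. Let $Q_k$ grow quickly, and use the $k$-th function on $(Q_{k-1},Q_k]$. The result is an approximating function $\psi$. For the limit pair, $\cS^\times(\psi)$ is null by the Borel--Cantelli lemma, while $\cS^\times(\psi,\bth)$ has positive measure by (ii).

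\medskip\noindent\emph{Proof of Lemma \ref{mult}.} \textbf{Step 1: the line.} Identify $\Z^4$ with the lattice $\{(\alpha,\alpha'):\alpha\in\Z[\sqrt2]^2\}$ in $\R^2\times\R^2$, where the dash denotes conjugation. An integer $7\times4$ matrix then gives a map $(u,w)\mapsto Cu+C'w$ into the space of vectors $(q,p_1,\dots,p_6)$. Let $W$ be its image and $\Gamma$ the image of the lattice. Put
$$k_2(w)=(w_1+w_2)/(4\Lambda),\qquad k_i(w)=iw_1+i^2w_2\quad(3\le i\le6).$$
Fix a line occurring in $\cU$. We choose the matrix so that, after rescaling the lattice in $\R^2\times\R^2$, the map $C$ is close to an isomorphism onto the span of the vectors $(1,\vv f(x))$, and $C'$ is close to
$$w\mapsto(0,0,-s_2k_2(w),\dots,-s_6k_6(w)).$$
The errors are to be sufficiently small in terms of $\Lambda$ and $\cU$.

These requirements define an open cone of matrices. In any open cone, the integer matrices which have rank $4$ and non-zero first row modulo every prime have positive density. This is a standard case of the sieve for congruence conditions of codimension at least two \cite{Ek}. We may therefore assume that $\Gamma=W\cap\Z^7$ and $q(\Gamma)=\Z$. By avoiding finitely many proper subspaces, we may also assume that no short non-zero integer vector is orthogonal to $W$. This makes the subtorus
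$$\T=\{\bth:(0,\bth)\in W\}\bmod\Z^6$$
as dense in $\R^6/\Z^6$ as we wish.

From now on $L$ is the line for which the vectors $(1,\vv f(x))$ span the image of $C$. It is defined over $\Q(\sqrt2)$. A rational form vanishing on this image vanishes on $W$, by conjugation. So for transcendental $x$ the multiples of $\vv f(x)$ are equidistributed in $\T$.

Write $y=qx-p_1$ and $qf_i(x)-p_i=s_i(y+m_i)$. The forms $m_i$ are independent of $x$ and vanish on the image of $C$. On $W$ they are therefore forms in $w$, with $m_1=0$ and $m_i$ close to $k_i$ for $i\ge2$. Any three of the forms $y+m_i$ are independent. Let $a$ and $b$ be the values of $q$ and $y$ at $Cu$. With the Euclidean norm on $w$, we have
\begin{equation}\label{close}
|m_2(w)|\le|w|/(2\Lambda),\qquad|q-a|+|y-b|\le|w|/(2\Lambda).
\end{equation}
Both $(q,y,w)$ and $(a,b,w)$ are coordinates on $W$. In either, $\Gamma$ has the same covolume, independent of $x$. We take this covolume as $V$.

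\medskip\noindent\textbf{Step 2: two mean values.} Let $i,j,l$ be distinct, $0<\ve_i\le\ve_j\le\ve_l\le1$ and $P\ge2$. Then
\begin{multline}\label{bb}
\int_0^1\#\{(q,p_i,p_j,p_l)\in\Z^4:\ 0<|q|\le P,\ |qf_r(x)-p_r|\le\ve_r\ (r=i,j,l)\}\,dx\\
\ll_LP\ve_i\ve_j\ve_l+\ve_i\log P.
\end{multline}
Indeed, such a quadruple lifts to a unique rational point of $W$. This point is determined by $w$, and hence by $m_j-m_i$ and $m_l-m_i$. These two numbers lie in a fixed fractional ideal of $\Q(\sqrt2)$. They are $O(\ve_j)$ and $O(\ve_l)$, and their conjugates are $O_L(|q|)$. So there are $\ll_L(1+2^r\ve_j)(1+2^r\ve_l)$ quadruples with $|q|\asymp2^r$. Each is counted on an interval of length $\ll2^{-r}\ve_i$. Summing over $r$ gives \eqref{bb}.

Next, for compact $\Omega\subset\R^4$, let $\Omega_Q$ be its image under $\operatorname{diag}(Q,Q^{-1/3},Q^{-1/3},Q^{-1/3})$. In either system of coordinates,
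\begin{equation}\label{mv}
\limsup_{Q\to\infty}\int_0^1\#\big(\Omega_Q\cap\Gamma\smallsetminus\{\vv0\}\big)\,dx\le\vol(\Omega)/V.
\end{equation}
It suffices to treat a box $\Omega$. By \eqref{bb}, the points with $|q|\le\delta Q$ contribute $O_{L,\Omega}(\delta)+o(1)$, so we may assume that $\Omega$ avoids $q=0$. Consider the lattice of points $(q/Q,p_1/Q,Q^{1/3}w)$. It has covolume $VQ^{-4/3}$. Multiplying a fixed basis by a unit of size $\asymp Q^{2/3}$ gives it a basis of vectors of length $O_L(Q^{-1/3})$. A point can contribute only if $p_1/q\in[-o(1),1+o(1)]$. It then contributes at most $Q^{-1/3}/|q|$ times the $y$-length of $\Omega$. The resulting bound is a Riemann sum for $\vol(\Omega)/V$. The same argument applies to $(a,b,w)$.

\medskip\noindent\textbf{Step 3: proof of (i).} The errors $|qf_i(x)-p_i|$ of a solution lie in one of $O_{L,T}(\log^5Q)$ boxes with dyadic sides at most $1$ and product $\asymp\psi(1)\asymp_{L,T}Q^{-2}$. There are $O((j+1)^5)$ such boxes in which the ratio of the longest to the shortest side is $2^j$. In these, the three shortest sides have product $\ll_{L,T}2^{-j/2}Q^{-1}$, and the shortest is $\ll_{L,T}Q^{-1/3}$.

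By \eqref{bb}, there is $M$ independent of $Q$ such that the solutions with $q<Q/M$, or with some error exceeding $MQ^{-1/3}$, account for measure at most $1/T$. For large $Q$ the remaining solutions lie in $\Gamma$, being integer points very close to $W$. They lie in a set $\Omega_Q$ with $\Omega$ fixed. By \eqref{mv}, it remains to estimate volumes.

Put $\Pi(w)=\prod_{i\ge3}|m_i(w)|$. Define the \emph{core} to be the cone
$$|w|/\Lambda\le|y|\le\tfrac12\min_{i\ge3}|m_i(w)|.$$
There $\prod_{i=1}^6|y+m_i|\asymp y^2\Pi(w)$, by \eqref{close}. Since $\Pi^{-1/2}$ is integrable on the unit circle,
\begin{equation}\label{shell}
\vol\{(y,w):\ y^2\Pi(w)\le1,\ r\le|y|/|w|\le2r\}\ll1\qquad(r>0).
\end{equation}

The part of $\{\prod_i|y+m_i|\le1\}$ outside the core has volume $O(1)$. To check this, integrate $\prod_i|y+m_i|^{-1/2}$ over the unit sphere, using a small absolute constant $c$.
\begin{itemize}
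\item Where $|y|\ge c$, at most two factors are small at once, and their zero sets are uniformly transversal.
\item Where $|y|<|w|/\Lambda$, substitute $y=Y/\Lambda$. The Jacobian cancels the factor $\Lambda$ coming from $i=1,2$. The factors become $Y$, $Y+\Lambda m_2$ and $Y/\Lambda+m_i$ $(i\ge3)$, and the same observation applies.
\item In the remaining region $|m_i|<2|y|$ for one $i\ge3$. The integral there is $\ll\iint|y|^{-1}|y+m_i|^{-1/2}\,dm_i\,dy\ll\int_0^cy^{-1/2}dy$.
\end{itemize}
Hence solutions outside the core account for measure $\ll V^{-1}\int_0^Q\psi(q)^{1/2}dq\ll1/T$. By \eqref{shell}, those in the core with $q<Q/\Lambda^2$ account for $\ll1/(\Lambda T)$.

Consider finally a solution in the core with $q\ge Q/\Lambda^2$. By \eqref{close}, $|a|\asymp q$ and $|b|\asymp|y|$, so
\begin{equation}\label{inv}
a^2b^2\,\Pi(w)\ll V^2T^{-4}.
\end{equation}
Multiplication by the unit $\omega=3+2\sqrt2$ acts by $(a,b,w)\mapsto(\omega a,\omega b,\omega^{-1}w)$. It preserves both $\Gamma$ and \eqref{inv}. So for the same $x$ there is a point of $\Gamma$ satisfying \eqref{inv} with $|a|\asymp Q$ and $\Lambda^{-1}\ll|b|/|w|\ll\Lambda^4$. It still lies in a set $\Omega_Q$ with $\Omega$ fixed. By \eqref{shell}, these conditions define a region of volume $\ll V/T$. This proves (i).

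\medskip\noindent\textbf{Step 4: proof of (ii).} For $1\le i,j<T$ let $\cB_{ij}\subset W$ be given by
$$
2^{-i-1}Q<q\le2^{-i}Q,\qquad\beta/2<y\le\beta,\qquad|w|\le2^j\beta,
$$
where $2^{4j}\beta^6=c\,\psi(2^{-i}Q)$ and $c$ is a small absolute constant. Each has volume $\asymp VT^{-2}$, and they have bounded overlap. By \eqref{close}, on $\cB_{ij}$ we have $\prod_r|qf_r(x)-p_r|<\psi(2^{1-i}Q)$.

For $\bth\in\T$ let $N(x,\bth)=\sum_{i,j}\#\{\vv v\in\Gamma:\vv v-(0,\bth)\in\cB_{ij}\}$. Unfolding the Haar integral over $\T$ gives, for large $Q$,
$$
\int_\T N\,d\bth\asymp1,\qquad\int_\T N^2\,d\bth=\frac1V\sum_{\cB,\cB'}\ \sum_{\vv v\in\Gamma}\vol\big(\cB\cap(\cB'-\vv v)\big).
$$
Here $\cB,\cB'$ run over the $\cB_{ij}$, and counting measure is used in the variable $q$. The terms with $\vv v=\vv0$ give $O(1)$. For the others, $\vv v\in\cB'-\cB$ and
$$\vol\big(\cB\cap(\cB'-\vv v)\big)\ll\vol(\cB)\vol(\cB')/\vol(\cB'-\cB).$$
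So \eqref{mv} gives $\iint N^2\,d\bth\,dx\ll1$. By the Cauchy--Schwarz inequality, $N>0$ on a subset of $[0,1]\times\T$ of measure $\gg1$.

It remains to localise $\bth$. Let $\chi$ be a continuous probability density on $\T$, supported on classes of shifts with $(L,\bth)\in\cU$. By equidistribution there is $h_0$, independent of $Q$, such that the average of $\chi(\bth-h\vv f(x))$ over $1\le h\le h_0$ exceeds $1/2$ for all $\bth$ and all $x$ outside a set of arbitrarily small measure. If $N(x,\bth)>0$, with denominator $q$, then for large $Q$ the denominator $q+h$ solves the inequality in (ii) for the shift $\bth-h\vv f(x)$. Hence the $\chi$-average of the measure in (ii) is $\gg1$. Some $\bth$ in the support of $\chi$ therefore satisfies (ii). \epf

\section{Final comments and open problems}

Theorem \ref{t4} shows that the conclusion of Theorem \ref{t1} cannot be had in the full generality of Theorem BV. We have not settled the following related questions.

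\medskip\noindent\textbf{Beyond admissible weights.} Admissibility is used only to cover the inhomogeneous solutions by finitely many chains. Is Theorem \ref{t1}B true for arbitrary non-increasing $\psi_1,\dots,\psi_n$?

\medskip\noindent\textbf{Beyond a single function.} Each example in Theorem \ref{t4} concerns one function $\psi$. The examples do not decide whether Theorem \ref{t2} holds for $C^1$ manifolds. Nor do they decide its multiplicative analogue, in which the homogeneous hypothesis is made for all $\psi$ with $\sum\psi(q)(\log q)^{n-1}<\infty$.

\end{document}
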